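\documentclass[letterpaper]{scrartcl}
\usepackage{mathtools,amssymb,amsthm,hyperref}
\usepackage[margin=.9in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\sd}{\mathsf d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\In}{\operatorname{In}}
\newcommand{\Out}{\operatorname{Out}}

\title{The Exact Convergence Rate for Extended-Source Internal DLA in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

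\begin{document}
\maketitle

\begin{abstract}
\noindent\textbf{Abstract.}
Internal DLA on $\frac1m\Z^2$ with an extended source converges to a Hele-Shaw flow. For concentrated sources with a smooth flow, Darrow bounded the error by $O(m^{-3/5})$ and conjectured that its order is $m^{-1}\log m$. We show that the largest inner and outer errors are both asymptotic to $\sqrt{2/\pi}\,m^{-1}\log m$, whatever the source. For larger $a$, an error of $a\,m^{-1}\log m$ has probability $m^{2-\pi a^2+o(1)}$. We then remove the smoothness hypothesis. Darrow's bound is false without it, but our result holds through all singularities of the flow once errors are measured by arrival times.
\end{abstract}

\tableofcontents

\section{Introduction}
Internal diffusion limited aggregation (IDLA) builds a random subset of $\Z^d$ one site at a time: a particle is released, walks at random until it finds an empty site, and stays there. The model goes back to Meakin and Deutch \cite{MD} and to Diaconis and Fulton \cite{DF}. When all particles start at the origin, Lawler, Bramson, and Griffeath \cite{LBG} showed that the cluster is asymptotically a ball. In the plane, the error at radius $r$ was bounded by $O(\log^2r)$ by Asselah and Gaudilli\`ere \cite{AG1} and by $O(\log r)$ by Jerison, Levine, and Sheffield \cite{JLS1}. In higher dimensions its order is $\sqrt{\log r}$ \cite{AG2,AG3,JLS2}. Averaged fluctuations converge to a variant of the Gaussian free field \cite{JLS3}; see \cite{BSY} for recent work on cylinders.

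Levine and Peres \cite{LP} allowed the particles to start from a general density, and identified the limit shape through an obstacle problem. Darrow \cite{D1} gave a rate for this convergence on $\frac1m\Z^2$. He assumed that the sources are concentrated inside the initial domain and that the limiting flow is smooth, and proved that the error is $O(m^{-3/5})$ outside an event of probability $e^{-m^{2/5}}$. This is the best rate we know of in the literature, and it underlies the central limit theorems of \cite{D2}. Darrow conjectured that the true order is $m^{-1}\log m$, and asked whether the hypotheses on the flow could be lifted.

In this paper we prove the conjecture and find the leading constant. It equals $\sqrt{2/\pi}$ over an interval of times and $1/\sqrt\pi$ at a fixed time. These are the values suggested by the maximum of the Gaussian field in \cite{JLS3}, although weak convergence to that field gives no control of the maximum. We also find the exact polynomial decay of the probability of a larger error. Finally, we treat flows that are not smooth, in which fronts may collide and holes may close. There the distance to the limit can be much larger than $m^{-3/5}$, but the error in the \emph{time} at which each site is occupied obeys the same sharp law.

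Three points need new arguments. The first is a sharp $\ell^2$ bound for the Green's function of the deterministic cluster, valid at singular boundary points (Lemma \ref{sharp}). The second is the outer bound. The iteration between early and late points in \cite{JLS1,D1} loses constant factors, so we replace it by an explicit rule for parking the particles. This rule builds on the ``flashing'' idea of \cite{AG1}, with divisible sandpile clusters in place of spheres. The third is the lower bound, where exact product martingales give Gaussian Laplace transforms. These let us run a truncated second moment argument of the kind used for log-correlated fields \cite{Ber,Kis}.

Sections \ref{background} and \ref{results} describe the model and state the results. Section \ref{sandpile} contains the deterministic estimates. Sections \ref{late} and \ref{early} bound the probabilities of late and early points, Section \ref{lower} shows that such points do occur, and Section \ref{proofs} assembles the proofs.

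\section{Background on extended-source IDLA}\label{background}
\begin{definition}
Let $D_0\subset\R^2$ be a bounded connected open set with smooth boundary, let $K\subset D_0$ be compact, and let $T>0$. A \emph{concentrated mass distribution} is an increasing family $(\nu_s)_{0\le s\le T}$ of measures on $K$ with $\nu_s(K)=s$. A \emph{discretization} consists of points $z_{m,1},z_{m,2},\ldots\in\frac1m\Z^2$ within distance $1/m$ of $K$ such that, for all $s$ and all bounded Lipschitz $h$,
\begin{equation}\label{disc}
\Big|m^{-2}\sum_{i\le m^2s}h(z_{m,i})-\int h\,d\nu_s\Big|\le\frac Cm\big(\|h\|_\infty+\operatorname{Lip}h\big).
\end{equation}
\end{definition}
In \cite{D1}, the density of $\nu_s$ is a finite sum of indicators of growing domains whose boundary curves have bounded length, and the $z_{m,i}$ list their lattice points in order of appearance. These curves meet $O(m)$ lattice cells, so \eqref{disc} holds. Our definition also allows point sources and sources on curves.

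\begin{definition}[Internal DLA]
Let $A_m(0)=\overline{D_0}\cap\frac1m\Z^2$. The set $A_m(i)$ consists of $A_m(i-1)$ and the first site outside it visited by an independent simple random walk from $z_{m,i}$. Non-integer arguments are rounded down.
\end{definition}

The scaling limit is described as follows \cite{LP}. Let $u_s$ be the smallest nonnegative function with $\Delta u_s\le\one_{D_0^c}-\nu_s$. We call $D_s=D_0\cup\{u_s>0\}$ the domain \emph{grown from} $(D_0,\nu_s)$; in the setting of \cite{D1} it is the smash sum. The sets $D_s$ are bounded, open, connected and increasing, and $\Delta u_s=\one_{D_s\setminus D_0}-\nu_s$. For $s<t$, the function $u_t-u_s$ solves the same problem with data $(D_s,\nu_t-\nu_s)$. If $G_D$ is the Green's operator of $-\Delta$ on $D$, the maximum principle gives
\begin{equation}\label{incr}
G_{D_s}(\nu_t-\nu_s)\le u_t-u_s\le G_{D_t}(\nu_t-\nu_s).
\end{equation}

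\begin{definition}
A point of $\partial D_s$ is \emph{regular} if, near it, $D_s$ is one side of a smooth arc. A time $s>0$ is \emph{regular} if all points of $\partial D_s$ are. Time $0$ is regular if $\partial D_s\to\partial D_0$ in $C^3$ as $s\downarrow0$. The flow is \emph{smooth} if $s\mapsto D_s$ is a smooth isotopy on $[0,T]$.
\end{definition}
For a smooth flow every time is regular. For any flow, almost every time is regular (Section \ref{required}).

\section{Main results}\label{results}
Put $(D)^r=\{x:d(x,D)<r\}$ and $(D)_r=\{x:d(x,D^c)>r\}$. The inner and outer errors at time $s$ are
\[
\In_m(s)=\inf\{r>0:(D_s)_r\cap\tfrac1m\Z^2\subset A_m(m^2s)\},\qquad
\Out_m(s)=\inf\{r>0:A_m(m^2s)\subset(D_s)^r\}.
\]

\begin{theorem}\label{main1}
Let $J\ne\{0\}$ be a compact interval of regular times. Put $k=1$ if $J$ is a single point and $k=2$ otherwise. Let $E_m$ be either $\sup_J\In_m$ or $\sup_J\Out_m$. Then, for $a>0$,
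\begin{equation}\label{law}
\PP\Big[E_m>a\,\frac{\log m}m\Big]=
\begin{cases}1-o(1)&\text{if }\pi a^2<k,\\ m^{k-\pi a^2+o(1)}&\text{if }\pi a^2>k.\end{cases}
\end{equation}
In particular, for a smooth flow and $J=[0,T]$, we have $mE_m/\log m\to\sqrt{2/\pi}$ in probability.
\end{theorem}

Some regularity is needed here, and it is needed even for the rate $m^{-3/5}$.

\begin{proposition}\label{hole}
There is a concentrated mass distribution, of the form considered in \cite{D1}, for which $\sup_s\max(\In_m(s),\Out_m(s))\ge m^{-1/2}(\log m)^{-2}$ with probability tending to $1$.
\end{proposition}

In that example the front reaches infinite speed, which suggests measuring errors in time. Define the arrival times
\[
\tau(x)=\inf\big(\{s:x\in D_s\}\cup\{T\}\big),\qquad \tau_m(x)=\inf\big(\{s:x\in A_m(m^2s)\}\cup\{T\}\big).
\]
Let $\Lambda$ be the Lipschitz constant of $\tau$, so that $1/\Lambda$ is the lowest speed of the front.

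\begin{theorem}\label{main2}
For every concentrated mass distribution we have $0<\Lambda<\infty$, and \eqref{law} holds with $k=2$ for both
\[
E_m=\Lambda^{-1}\max_{\frac1m\Z^2}(\tau_m-\tau)\qquad\text{and}\qquad E_m=\Lambda^{-1}\max_{\frac1m\Z^2}(\tau-\tau_m).
\]
Moreover, there is a constant $C$ such that $\PP[\max|\tau_m-\tau|>CL/m]\le e^{-L}$ for all large $m$ and $\log m\le L\le\sqrt m$.
\end{theorem}
For a smooth flow, the case $L=m^{2/5}$ of the last statement recovers the main theorem of \cite{D1}.

\subsection{Overview of notation}
Throughout, $\ell=\log m$, and $c,C$ are positive constants independent of $m$. We continue $\nu_s$ past time $T$ with a point source at a fixed $y_0\in K$. Negative times are read as $0$.

From now on, lattice objects live on $\Z^2$. We write $A_s=mA_m(m^2s)$, $z_i=mz_{m,i}$, and $\mu_s=\sum_{i\le m^2s}\one_{z_i}$. The site where particle $i$ settles is $X_i$, and $o$ is a site nearest to $my_0$. An inclusion $mD\subset S$ with $S\subset\Z^2$ refers to the sites of $mD$. On the lattice, $\Delta h(x)=\sum_{y\sim x}(h(y)-h(x))$ and $\ip fh=\sum fh$. The Green's function $G_S(\cdot,y)$ solves $-\Delta G_S(\cdot,y)=\one_y$ on $S$ and vanishes off $S$. The mass of a measure $\mu$ is $|\mu|$.

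We write $\gamma_m\leadsto\gamma$ if the image of $\gamma_m/m$ under $x\mapsto x/m$ converges weakly to $\gamma$. Several lemmas concern times, points and measures that converge along an arbitrary sequence of values of $m$. By passing to subsequences, they yield bounds uniform in these parameters.

Given a time $s^*$ and a measure $\gamma$ compactly supported in $D_{s^*}$, the \emph{speed} of $\gamma$ is $v_\gamma=|\nabla G_{D_{s^*}}\gamma|$. It is defined at the regular points of $\partial D_{s^*}$.

\subsection{Required lemmas}\label{required}
We use three known facts about nonnegative solutions of $\Delta u=\varphi\one_{\{u>0\}}$ in a planar domain, where $\varphi\ge\frac12$ is Lipschitz.
\begin{itemize}
\item[(F1)] \cite{Caf,KN,PSU} Solutions satisfy interior $C^{1,1}$ bounds, and locally uniform limits of solutions are solutions. They are nondegenerate: $\sup_{B_r(x)}u\ge r^2/8$ for $x\in\overline{\{u>0\}}$. If $\varphi=1$, entire solutions with bounded second derivatives are convex. If $\varphi=1$ and $u_j\to u$, then near a regular point of $u$ the free boundaries of $u_j$ are smooth arcs converging in every $C^n$.
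\item[(F2)] \cite[Theorem 5.2]{Sak} If $\varphi=1$, then $\bar z-4\partial u$ is a Schwarz function, so a point $x\in\partial\{u>0\}$ that is neither regular nor isolated is of one of three types. At a \emph{degenerate} point, $\{u=0\}$ is locally a subset of an analytic arc, accumulating at $x$. At a \emph{double} point, $\{u>0\}$ locally consists of two domains bounded by distinct analytic arcs tangent at $x$. At a \emph{cusp}, $\{u>0\}$ is locally the univalent image of an upper half-disk under a map $P$, holomorphic near $0$, which sends the diameter to the free boundary and has $P(0)=x$ and $P'(0)=0\ne P''(0)$.
\item[(F3)] \cite[Theorem 1.1]{FRS}, extending \cite{Mon}. Let $u^t$ be a continuous increasing family of solutions in a disk, with $\varphi=1$. Suppose that, for each $t$ and each compact subset of $\{u^t>0\}$ in the boundary circle, there is $c>0$ with $u^{t'}-u^t\ge c(t'-t)$ on that set for all $t'>t$. Then for almost every $t$ all free boundary points are regular.
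\end{itemize}

By \eqref{incr} and Hopf's lemma, $u_s\ge cs\,d(\cdot,D_0^c)$. If $u_s(y)=0$ and $d(y,D_0)\le r$ with $r$ small, the mean of $u_s$ over $B_{4r}(y)$ therefore lies between $csr$ and $Cr^2$. Hence
\begin{equation}\label{start}
(D_0)^{cs}\subset D_s\quad\text{for small }s>0.
\end{equation}
So for $s>0$ the facts above apply near $\partial D_s$ with $\varphi=1$. By \eqref{incr} and (F3), almost every time is regular. By (F1), $D_t\subset(D_s)^{o(1)}$ as $t\downarrow s$, and $\partial D_t\to\partial D_s$ in $C^3$ as $t\to s$ if $s$ is regular.

To treat time $0$ like all other times, fix $u^0\ge0$ that is smooth on $\overline{D_0}$, zero outside, and equal to $\frac12d(\cdot,D_0^c)^2$ near $\partial D_0$. Put $\hat u_s=u_s+u^0$. In a fixed neighborhood of $D_0^c$ we have $\{\hat u_s>0\}=D_s$ and $\Delta\hat u_s=\varphi\one_{D_s}$, where $\varphi\ge\frac34$ is Lipschitz and $\varphi=1$ off $D_0$. Thus (F1) applies to $\hat u_s$ there, uniformly in $s$.

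\begin{lemma}\label{structure}
Let $s^*\in[0,T]$.
\begin{itemize}
\item[(a)] All but finitely many points of $\partial D_{s^*}$ are regular, and $G_{D_s}\to G_{D_{s^*}}$ on $D_{s^*}$ as $s\to s^*$.
\item[(b)] Let $\gamma\neq0$, and suppose $v_\gamma\ge v>0$ at all regular points near $x^*\in\partial D_{s^*}$. For any $v'<v$ and $M>0$, we have $G_{D_{s^*}}\gamma\ge v'|\nabla\hat u_{s^*}|+M\hat u_{s^*}$ near $x^*$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Near a degenerate point, $\Delta u_{s^*}=1$ almost everywhere. So $u_{s^*}$ is analytic there and vanishes on the whole arc. By (F2), the degenerate points then form an open and closed subset of $\partial D_{s^*}$. This subset is a union of Jordan curves, each with $D_{s^*}$ on both sides. It is empty because $D_{s^*}$ is connected. The remaining non-regular points do not accumulate, so they are finite in number.

As $s\uparrow s^*$, the sets $D_s$ exhaust $D_{s^*}$. As $s\downarrow s^*$, the function $G_{D_s}(\cdot,y)-G_{D_{s^*}}(\cdot,y)$ decreases to a bounded harmonic function on $D_{s^*}$. Since $D_s\subset(D_{s^*})^{o(1)}$, an exterior disk barrier shows that the limit vanishes at each regular point. Finite sets are polar, so the limit is zero.

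(b) Let $p=G_{D_{s^*}}\gamma$ and $d=d(x,D_{s^*}^c)$, and let $x\to x^*$ in $D_{s^*}$. We always have $\hat u_{s^*}\le Cd^2$ and $|\nabla\hat u_{s^*}|\le Cd$. At a regular or double point, $p$ and $\hat u_{s^*}$ are smooth up to the boundary of each local component. Thus $p\ge(v-o(1))d$ and $|\nabla\hat u_{s^*}|=(1+o(1))d$. At an isolated point, $p$ has a positive limit. At a cusp, write $x=P(w)$. Then $p\ge c\operatorname{Im}w$, while $d\le|P(w)-P(\operatorname{Re}w)|\le C|w|\operatorname{Im}w$, so $p/d\to\infty$. The claim follows in each case.
\end{proof}

\begin{lemma}\label{speed}
Let $s_j\to s^*\in[0,T]$ and $t_j\downarrow0$. Let $\gamma_j\to\gamma\ne0$ weakly, with supports in a fixed compact subset of $D_{s^*}$.
\begin{itemize}
\item[(a)] Suppose $s^*$ is regular, and extend $v_\gamma$ to a bounded, positive, continuous function. For small $\eps>0$ and large $j$, the domain grown from $(D_{s_j},t_j\gamma_j)$ lies between the two sets $\{d(\cdot,D_{s_j})<t_j(v_\gamma\pm\eps)\}$.
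\item[(b)] If $t_j\gamma_j=\nu_{s_j+t_j}-\nu_{s_j}$ and $s_j+t_j\le T$, then $v_\gamma\ge1/\Lambda$ at every regular point of $\partial D_{s^*}$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Take a smooth $\psi>0$ and a constant $\kappa>0$. Outside $D_{s_j}$ put $W=\frac\kappa2(t_j\psi-d(\cdot,D_{s_j}))_+^2$. Inside, let $W$ be $t_jG_{D_{s_j}}\gamma_j$ plus the harmonic extension of these boundary values. The extension has gradient $O(t_j^2)$. So the outward normal derivative of $W$ jumps by $t_j(v_\gamma-\kappa\psi+o(1))$ across $\partial D_{s_j}$. Also $\Delta W=\kappa+o(1)$ on $\{W>0\}\setminus\overline{D_{s_j}}$. Thus $W$ is a supersolution of the obstacle problem if $\kappa<1$ and $\kappa\psi>v_\gamma$, and a subsolution if $\kappa>1$ and $\kappa\psi<v_\gamma$. Take $\kappa$ close to $1$ and $\psi$ close to $v_\gamma$.

(b) By \eqref{incr} and Lemma \ref{structure}(a), $(u_{s_j+t_j}-u_{s_j})/t_j\to G_{D_{s^*}}\gamma$ boundedly almost everywhere near the boundary. Taking Laplacians near a regular point, $t_j^{-1}\one_{D_{s_j+t_j}\setminus D_{s_j}}$ converges weakly to $v_\gamma$ times arclength. Consider a thin rectangle of width $\eta$ centered at this point, with its long sides normal to the boundary. Each segment crossing it in the long direction meets $D_{s_j+t_j}\setminus D_{s_j}$ in length at least $t_j/\Lambda$. So the integral of $v_\gamma$ over the arc in the rectangle is at least $\eta/\Lambda$. Let $\eta\to0$.
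\end{proof}

\subsection{The recurrent potential kernel}
Let $g$ be the potential kernel of $\Z^2$, normalized by $\Delta g=\one_0$. It satisfies $g(x)=\frac1{2\pi}\log|x|+c_g+O(|x|^{-2})$. For this expansion, and for the discrete Harnack, gradient and mean value inequalities, see \cite{LL}.

For a signed measure $\lambda$ on $\R^2$, define a function $[\lambda]$ on $\Z^2$ as follows. Move the mass $m^2\lambda(dy)$ to $my$, and share it among the corners of its lattice cell with bilinear weights. Suppose $\phi$ is supported in a fixed disk, and $\Delta\phi$ is a bounded function minus a measure of bounded mass on $K$. Then $\tilde\phi=g*[\Delta\phi]$ satisfies
\begin{equation}\label{tilde}
\Delta\tilde\phi=[\Delta\phi],\qquad |\tilde\phi(x)-m^2\phi(x/m)|\le C\ell\quad\text{if }d(x,mK)\ge cm.
\end{equation}
Indeed, $\Delta\phi$ has total mass zero, and the bilinear interpolation of $g$ differs from $\frac1{2\pi}\log|x|+c_g$ by a locally integrable function that is $O(|x|^{-2})$ at infinity.

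\section{The divisible sandpile and its Green's function}\label{sandpile}
For a finitely supported measure $\mu$ on $\Z^2$, let $U[\mu]$ be the smallest nonnegative function with $\Delta U\le\one_{A_0^c}-\mu$. This is the odometer of the divisible sandpile \cite{LP}. Put
\[
S[\mu]=A_0\cup\{U[\mu]>0\},\qquad\theta[\mu]=\mu+\Delta U[\mu],
\]
and write $U_s,S_s,\theta_s$ when $\mu=\mu_s$. All three increase with $\mu$. We have $0\le\theta[\mu]\le\one_{A_0^c}$, with equality on the right on $S[\mu]$. Summation by parts gives $\ip h{\theta[\mu]}=\ip h\mu$ for $h$ harmonic on $S[\mu]$. For $\mu\le\mu'$,
\begin{equation}\label{dincr}
G_{S[\mu]}(\mu'-\mu)\le U[\mu']-U[\mu]=G_{S[\mu']}\big(\mu'-\mu-\theta[\mu']+\theta[\mu]\big).
\end{equation}

Fix a compact $K'\supset K$, a connected open $\cB\supset K'$, and $c_0>0$; constants may depend on them. All lattice source measures below have mass $O(m^2)$ and live within distance $2$ of $mK'$. Their clusters lie in $B_{Cm}(0)$ \cite{LP}. We call $\mu$ \emph{admissible} if $m(\cB)^{c_0}\subset S[\mu]$; then $\theta[\mu]$ is supported within one step of $S[\mu]$. Usually $K'=K$ and $(\cB)^{c_0}\subset D_0$, so that admissibility is automatic.

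If $h\ge0$ is harmonic on $m\cB$, then $h\asymp h(o)$ and $|\nabla h|\le Ch(o)/m$ within distance $cm$ of $mK'$. We write $\beta\preceq\beta'$ if $\ip h\beta\le\ip h{\beta'}$ for all such $h$. For example, this holds if $|\beta'|\ge C|\beta|$.

Suppose $\beta\preceq\beta'$, $V\ge0$ and $\Delta V\le\chi-\beta'$. Then $V'=V+G_{m\cB}(\beta-\beta')$ equals $V$ off $m\cB$. It satisfies $\Delta V'\le\chi-\beta$, because the exit distribution of $\beta$ from $m\cB$ is dominated by that of $\beta'$. It is nonnegative if $V\ge G_{m\cB}\beta'$, which is automatic when $\chi=0$ on $m\cB$. We call this operation \emph{sweeping}. Together with \eqref{dincr}, it gives
\begin{equation}\label{sweep}
S[\mu+\beta]\subset S[\mu+\beta']\qquad\text{for admissible $\mu$ and $\beta\preceq\beta'$.}
\end{equation}

\subsection{Rough bounds}
The next lemma assumes nothing about the boundary of the cluster.

\begin{lemma}\label{rough}
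Let $\mu$ be admissible, $S=S[\mu]$, and $q_S=mG_S(\cdot,o)$. For all $x\in S$:
\begin{itemize}
\item[(a)] $G_S(x,y)\ge c\,d(x,S^c)/m$ for $y$ within distance $2$ of $mK'$.
\item[(b)] $G_S(x,y)\le Cq_S(x)/(1+|x-y|)$ for all $y$, and $G_S(x,x)\le C\log(2+q_S(x))$.
\item[(c)] If $|\beta|=rm$ with $r\ge C$, then $B_{cr}(x)\subset S[\mu+\beta]$ and $U[\mu+\beta](x)\ge cr^2$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $U=U[\mu]$ and $d_x=d(x,S^c)$.

(a) We start from the discrete Hopf bound
\begin{equation}\label{hopf}
G_{A_0}(x,o)\ge c\,d(x,A_0^c)/m,\qquad x\in A_0.
\end{equation}
At depth greater than a constant, it follows by comparison with an interior disk of radius $cm$. Every other site of $A_0$ is joined to such a site by a path in $A_0$ of bounded length.

We next show that, for a unit lattice vector $e$,
\begin{equation}\label{grad}
U(x)-U(x+e)\le Cq_S(x),\qquad x\notin m\cB.
\end{equation}
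Let $\Gamma_0$ be the set of sites of $A_0$ adjacent to $A_0^c$. The left side of \eqref{grad} is nonpositive off $S$. On $S$ its Laplacian is at least $-\one_{\Gamma_0}-\mu+\mu(\cdot+e)$. So it is at most
\[
\sum_{y\in\Gamma_0}G_S(x,y)+\sum_y\mu(y)\big(G_S(x,y)-G_S(x,y-e)\big).
\]
The second sum is at most $Cq_S(x)$ by the gradient estimate. For the first, $G_S(x,\cdot)$ is nonnegative and superharmonic on $A_0$, so it equals $G_{A_0}\lambda$ there for some $\lambda\ge0$. Exit probabilities sum to one, so $\sum_{y\in\Gamma_0}G_{A_0}(y,\cdot)\le1$. The first sum is thus at most $|\lambda|$, and $|\lambda|\le Cq_S(x)$ by \eqref{hopf}. This proves \eqref{grad}.

Claim (a) is clear for $x\in m(\cB)^{c_0/2}$, where $G_S(x,y)\ge c$. For other $x$, it suffices by Harnack's inequality to prove $q_S(x)\ge cd_x$. Let $r=\frac14\min(d_x,c_0m)$, so that $r\asymp d_x$. The disk $B_r(x)$ contains a disk of radius $cr$ that lies in $A_0$ or avoids it. In the first case, \eqref{hopf} gives a site with $q_S\ge cr$. In the second case $\Delta U=1$ on that disk, so $U$ changes by at least $cr$ along some edge, and \eqref{grad} again gives such a site. Harnack's inequality transfers the bound to $x$. If $r$ is bounded, we use $\{x\}$ as the small disk and note that $q_S(x)\ge q_S(y)/4$ for $y\sim x$.

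(b) Let $\xi_n$ be a walk from $x$, and let $\sigma_r$ be its exit time from $S\cap B_r(x)$. We claim that $\EE\sigma_r\le Crq_S(x)$ for $1\le r\le c_1m$, with $c_1$ small. For $r\le d_x$ this follows from (a). Otherwise $B_r(x)$ lies within $2r$ of $S^c$, so it is far from the sources and meets $mD_0$ only in a thin collar. Let $\sd$ be the signed distance to $m\partial D_0$, positive outside, and put $W=U+(2-\sd)_+^2$. Then $\Delta W\ge\frac12$ on $S\cap B_r(x)$. Since $U\ge0$, $|\Delta U|\le1$ away from the sources, and $U=0$ off $S$, Harnack's inequality gives $U(y)\le Cd_y^2$. By (a),
\[
W(y)\le C(1+d_y^2)\le C+Crq_S(y)\qquad\text{for }|y-x|\le r+1.
\]
Optional stopping yields $\EE\sigma_r\le C\,\EE W(\xi_{\sigma_r})\le Crq_S(x)$, as claimed.

Since $\EE|\xi_{\sigma_r}-x|^2=\EE\sigma_r$, the walk reaches distance $r$ before leaving $S$ with probability at most $Cq_S(x)/r$. This extends to all $r$, because $S\subset B_{Cm}(0)$. Between reaching distances $2^jr$ and $2^{j+1}r$, the walk spends expected time at most $Cr^2$ in $B_r(x)$. Summing over $j$ gives $\sum_{y\in B_r(x)}G_S(x,y)\le Crq_S(x)$. The function $G_S(x,\cdot)$ is subharmonic off $x$, so the mean value inequality gives the first bound. For the second, compare with $G_{B_r(x)}$ at $r=2+q_S(x)$.

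(c) By \eqref{dincr} and (a), adding mass $Cm$ makes the odometer exceed $1$ on $S$. Since $\Delta U\le1$, the odometer is then positive at all neighbors of $S$. Repeating this, half of $\beta$ enlarges the cluster by $cr$ layers. By \eqref{dincr} and (a), the other half adds at least $cr^2$ to the odometer on $S$.
\end{proof}

\subsection{Comparison with the flow}
\begin{lemma}\label{compare}
There is $\delta=C\sqrt\ell/m$ such that $mD_{s-\delta}\subset S_s\subset mD_{s+\delta}$ for $0\le s\le T+1$. Also $(D_s)^{ct}\subset D_{s+t}$ for $s+t\le T+1$, so $\Lambda<\infty$.
\end{lemma}
\begin{proof}
Take $K'=K$ and $(\cB)^{c_0}\subset D_0$. By \eqref{start} and Lemma \ref{rough}(c), there is $t_0=O(1/m)$ such that both $mD_{t_0}$ and $S_{t_0}$ contain $(mD_0)^2$. By \eqref{disc} and the Harnack and gradient estimates, there is $t_1=O(1/m)$ with
\[
\mu_s\preceq[\nu_{s+t_1}-\nu_{t_0}],\qquad[\nu_s]\preceq\mu_{s+t_1}-\mu_{t_0}.
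\]
We claim that, off $m\cB$,
\begin{equation}\label{odo}
U_s(x)\le m^2u_{s+t_1}(x/m)+C\ell,\qquad m^2u_s(x/m)\le U_{s+t_1}(x)+C\ell.
\end{equation}
For the first bound, let $\phi=u_{s+t_1}-u_{t_0}$ and $V=\tilde\phi+C\ell$. Then $\Delta V\le\one_{A_0^c}-[\nu_{s+t_1}-\nu_{t_0}]$, and $V\ge0$ by \eqref{tilde} and the minimum principle. Sweeping gives $U_s\le V$ off $m\cB$.

For the second, sweep $U_{s+t_1}-U_{t_0}$ to obtain $V'\ge0$ with $\Delta V'\le[\one_{D_0^c}]-[\nu_s]$. The function $\tilde u_s-V'$ is subharmonic on $(mD_s)_2$. Elsewhere it is at most $C\ell$, by \eqref{tilde} and (F1). The maximum principle completes the proof of \eqref{odo}.

If $x\in S_s\setminus A_0$, then $U_{s+\delta/2}(x)\ge c(m\delta)^2$ by Lemma \ref{rough}(c). When the constant in $\delta$ is large, \eqref{odo} gives $x\in mD_{s+\delta}$. Conversely, let $y\in D_s$. By (F1), some site within $C\sqrt\ell$ of $my$ either lies in $A_0$ or has $m^2u_s(\cdot/m)$ larger than the error in \eqref{odo}. That site lies in $S_{s+t_1}$. Lemma \ref{rough}(c) now gives $mD_s\subset S_{s+\delta}$. For fixed $t>0$, it also gives $U_{s+t}\ge c(tm)^2$ on $B_{ctm}(my)$. Letting $m\to\infty$ in \eqref{odo}, we obtain $B_{ct}(y)\subset D_{s+t}$.
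\end{proof}
The same proof works with $[\nu_s]$ in place of $\mu_s$. Its constants are uniform over initial domains that converge in $C^3$. We keep the notation $\delta$ below.

\subsection{The sharp $\ell^2$ bound}
The constants in the main theorems come from the following lemma. It says that no boundary geometry produces more variance than a half-plane.

\begin{lemma}\label{sharp}
Let $s\to s^*\in[0,T]$, let $(\cB)^{c_0}\Subset D_{s^*}$, and let $\gamma_m\leadsto\gamma\neq0$. Let $S=S[\mu_s+\beta]$ with $|\beta|=O(m\ell)$. Let $\zeta\in S$ satisfy $d(\zeta,S_s^c)\le1$ and $\zeta/m\to x^*$. If $v_\gamma\ge v>0$ at all regular points near $x^*$, then
\[
\|G_S(\cdot,\zeta)\|_2^2\le(1+o(1))\,\frac{\ell}{2\pi v^2}\,\big(G_S\gamma_m(\zeta)\big)^2.
\]
\end{lemma}
\begin{proof}
By \eqref{sweep} and Lemma \ref{compare}, $x^*\in\partial D_{s^*}$. Put $q=G_S\gamma_m$ and $f=G_S(\cdot,\zeta)/q(\zeta)$. Then $\ip f{\gamma_m}=1$, and Lemma \ref{rough}(b) gives
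\begin{equation}\label{decay}
f(x)\le C/(1+|x-\zeta|).
\end{equation}
Write $D=D_{s-\delta}$ and $u=\hat u_{s-\delta}$, so that $mD\subset S_s$.

\emph{Step 1: a lower bound for $q$.} We show that for each $v'<v$ there is $\eta>0$ with
\begin{equation}\label{qlower}
q(x)\ge v'm|\nabla u(x/m)|-C\ell\qquad\text{on }B_{\eta m}(mx^*).
\end{equation}
The argument is a lattice version of Caffarelli's proof of directional monotonicity \cite{Caf}. Fix a large $M$, and choose $\eta$ so that the conclusion of Lemma \ref{structure}(b) holds on $B_{3\eta}(x^*)$. The set $S/m$ eventually covers each compact subset of $D_{s^*}$. Hence $\liminf q(m\,\cdot)/m\ge G_{D_{s^*}}\gamma$, locally uniformly in $D_{s^*}\setminus K'$. Also $u\to\hat u_{s^*}$ in $C^1$ near $x^*$, and $\hat u_{s^*}$ and its gradient vanish off $D_{s^*}$. Therefore
\[
q(x)\ge m\big(v'|\nabla u|+Mu\big)(x/m)-o(m)\qquad\text{on }B_{3\eta m}(mx^*).
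\]
Take $x_1\in B_{\eta m}(mx^*)$ and a unit vector $e\in\R^2$. Let $\nabla_e$ be the corresponding linear combination of the two forward differences, and put
\[
\Phi(x)=q(x)-v'\nabla_e\tilde u(x)-\frac Mm\Big(\tilde u(x)-\frac{|x-x_1|^2}8\Big).
\]
On $B_{\eta m}(x_1)\cap(mD)_3$ we have $\Delta\tilde u\ge\frac34$ and $|\Delta\nabla_e\tilde u|\le C/m$. So $\Phi$ is superharmonic there if $M$ is large. By \eqref{tilde}, $\Phi>0$ near the circle $\partial B_{\eta m}(x_1)$, and $\Phi\ge-C\ell$ off $(mD)_3$. Thus $\Phi(x_1)\ge-C\ell$, which gives \eqref{qlower}.

\emph{Step 2: blow-up limits.} Let $\ell^2\le r\le m/\ell$. Along a subsequence, $(m/r)^2u((\zeta+ry)/m)$ converges in $C^1_{\rm loc}$ to an entire solution $u_\infty(y)$ with $\varphi=1$. By (F1), $Z=\{u_\infty=0\}$ is convex, and it contains $0$. Along a further subsequence, $rf(\zeta+ry)$ converges locally uniformly on $Z^c$ to a harmonic function $F$ with $0\le F\le C/|y|$. We claim that, for all $R>1$,
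\begin{equation}\label{block}
\int_{Z^c\cap\{1<|y|<R\}}F^2\le\frac{\log R}{2\pi v^2}+C.
\end{equation}

Suppose $Z$ contains no line. Then $Z^c$ is connected and contains a sector of opening $\alpha>\pi$. A positive harmonic function on that sector is at least $c|y|^{-\pi/\alpha}$ far along its bisector. This is incompatible with $F\le C/|y|$, so $F=0$.

Suppose instead that $Z\ne\R^2$ contains a line. By convexity, $u_\infty=\frac12d(\cdot,Z)^2$, and $Z^c$ consists of one or two half-planes. On the $j$th half-plane, the bound $F\le C/|y|$ implies that $F$ is the Poisson integral of a finite measure. Let $b_j$ be its mass.

For $\lambda>0$, the function $f\wedge(\lambda/r)$ is superharmonic on $S$, and
\[
\sum_Sq\cdot(-\Delta)\big(f\wedge\tfrac\lambda r\big)=\ip{f\wedge\tfrac\lambda r}{\gamma_m}\le1.
\]
All terms on the left are nonnegative. Restrict to compact subsets of $Z^c$, use \eqref{qlower}, and let $v'\uparrow v$. This gives
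\begin{equation}\label{level}
v\int_{Z^c}d(y,Z)\,(-\Delta)(F\wedge\lambda)\le1\qquad\text{for every }\lambda>0.
\end{equation}
Choose coordinates in which the $j$th half-plane is $\{y_2>0\}$. As $\lambda\to0$, the function $\lambda^{-1}F(y/\lambda)$ converges locally uniformly to $F_j=b_jy_2/(\pi|y|^2)$. The level set $\{F_j=1\}$ is a circle of length $b_j$, on which $y_2|\nabla F_j|=1$. So $\int y_2(-\Delta)(F_j\wedge1)=b_j$. By scaling and lower semicontinuity, \eqref{level} yields $\sum_jb_j\le1/v$.

The Poisson kernel at height $h$ has squared $L^2$ norm $1/(2\pi h)$. So heights between $1$ and $R$ contribute at most $\sum_jb_j^2\log R/(2\pi)$ to \eqref{block}. Heights below $1$ contribute $O(1)$, since $F\le C/|y|$. This proves \eqref{block}.

\emph{Step 3: summing over scales.} By nondegeneracy, the rescaled sets $m\overline D$ eventually avoid each compact subset of the interior of $Z$. Also $\partial Z$ has measure zero. So for fixed $R$, large $m$, and all $r\in[\ell^2,m/\ell]$,
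\[
\sum_{x\in m\overline D,\ r\le|x-\zeta|<Rr}f(x)^2\le\frac{\log R}{2\pi v^2}+C,
\]
with $C$ independent of $R$. By \eqref{decay}, distances below $\ell^2$ or above $m/\ell$ contribute $O(\log\ell)$ in total. Summing over $r=\ell^2R^j$ and then letting $R\to\infty$ gives the required bound for the sum over $m\overline D$.

It remains to treat $E=S\setminus m\overline D$. On $E$ we have $\theta[\mu_s+\beta]=1$ and $\theta_{s-3\delta}=0$. So \eqref{dincr} gives $\sum_Ef\le\ip f{\mu_s+\beta-\mu_{s-3\delta}}\le C\ell$. Splitting at distance $\ell$ from $\zeta$ and using \eqref{decay}, we get $\sum_Ef^2=O(\log\ell)$.
\end{proof}

\section{Late points are rare}\label{late}
The next inequality is a multiplicative form of the comparison with independent walks in \cite{LBG,AG1}.

\begin{lemma}\label{product}
Let $t<s$ and $\zeta\in S_t\setminus A_0$. Let $f$ be a positive multiple of $G_{S_t}(\cdot,\zeta)$ with $\|f\|_\infty\le\frac12$. Then
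\[
\log\PP[\zeta\notin A_s]\le-\ip f{\mu_s-\mu_t}+\big(\tfrac12+\|f\|_\infty\big)\|f\|_2^2.
\]
The same bound holds if particles are halted on leaving $S_t$.
\end{lemma}
\begin{proof}
Follow particle $i$ until it settles, leaves $S_t$, or hits $\zeta$, and let $X_i'$ be its position then. By optional stopping, $\prod_{i\le m^2s}(1-f(X_i'))/(1-f(z_i))$ has mean $1$. If $\zeta$ stays empty, no particle hits it, so those $X_i'$ that lie in $S_t$ are distinct sites outside $A_0$. Hence
\[
\PP[\zeta\notin A_s]\prod_{x\in S_t\setminus A_0}(1-f(x))\le e^{-\ip f{\mu_s}}.
\]
Since $U_t(\zeta)\ge0$, we have $\sum_{S_t\setminus A_0}f\le\ip f{\mu_t}$. Now use $-\log(1-y)\le y+y^2/2+y^3$ on $[0,\frac12]$.
\end{proof}

\begin{proposition}\label{lateprop}
\begin{itemize}
\item[(a)] For $0\le t<s\le T$, we have $\PP[S_t\not\subset A_s]\le m^Ce^{-cm(s-t)}$. This also holds if particles are halted on leaving $S_t$.
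\item[(b)] Let $\zeta\notin A_0$ with $\zeta/m\to x^*$, and let $\sigma=\tau(\zeta/m)<s\le T$ with $s\to s^*$. Suppose $\frac m\ell(\nu_s-\nu_\sigma)\to\gamma\ne0$, and $v_\gamma\ge v>0$ at all regular points near $x^*$. Then $\PP[\zeta\notin A_s]\le m^{-\pi v^2+o(1)}$.
\end{itemize}
\end{proposition}
\begin{proof}
(a) For each $\zeta$, take $f=cG_{S_t}(\cdot,\zeta)/q_{S_t}(\zeta)$. By Lemma \ref{rough}(b), $\|f\|_\infty\le\frac12$ and $\|f\|_2^2\le C\ell$. By Harnack's inequality, $f\ge c/m$ at the sources.

(b) Put $t=\sigma+\ell^{3/4}/m$ and $\gamma_m=(\mu_s-\mu_t)/\ell$. By \eqref{disc}, $\gamma_m\leadsto\gamma$. Take $f=2\pi v^2G_{S_t}(\cdot,\zeta)/G_{S_t}\gamma_m(\zeta)$, so that $\ip f{\mu_s-\mu_t}=2\pi v^2\ell$. By Lemma \ref{compare}, $d(\zeta,S_t^c)\ge c\ell^{3/4}$, so Lemma \ref{rough}(a,b) gives $\|f\|_\infty\to0$. Since $\zeta\notin S_{\sigma-2\delta}$, Lemma \ref{sharp} gives $\|f\|_2^2\le(2\pi v^2+o(1))\ell$. Apply Lemma \ref{product}.
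\end{proof}

\section{Early points are rare}\label{early}
To bound the cluster from outside, we may move the particles by any rule, even past empty sites, provided they end at distinct sites. This is the least action principle \cite{DF,FLP}.

\begin{lemma}\label{least}
Start from the configuration $\one_{A_0}+\mu_s$. Consider a procedure that repeatedly chooses a particle, using the past and extra randomness, and moves it one random walk step. Suppose it ends with at most one particle per site. Then it can be coupled with IDLA so that it visits every site of $A_s\setminus A_0$.
\end{lemma}
\begin{proof}
Give each site an independent stack of uniform steps, and let both processes use the next unused step at each move. Consider the first time IDLA would use more steps at some site $x$ than the procedure uses in total. At that time IDLA has had as many departures from $x$ as the procedure, and no more arrivals. So $x$ holds at most one particle, and IDLA does not move it. Thus the procedure uses every step that IDLA uses.
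\end{proof}

The next lemma gives a rule that spreads particles with expected density at most one.

\begin{lemma}\label{flash}
Let $\mu$ be admissible and $S^t=S[\mu+t\beta]$. Draw $t$ uniformly from $[0,1]$, and stop a walk from $x$ when it is first outside $S^t$. Let $f(x)$ be the probability that it stops in a given finite set $Q$. Then $f$ is harmonic on $S^0$, and $\ip f\beta\le|Q\setminus S^0|$.
\end{lemma}
\begin{proof}
The set $S^t$ is piecewise constant in $t$, and $\theta[\mu+t\beta]$ is continuous. On an interval where $S^t$ is constant, \eqref{dincr} gives $\partial_t\theta[\mu+t\beta]=\beta+\Delta G_{S^t}\beta$. This is the exit distribution of $\beta$ from $S^t$. Integrating in $t$, we get $\ip f\beta=\sum_Q(\theta[\mu+\beta]-\theta[\mu])$.
\end{proof}

\begin{proposition}\label{earlyprop}
Let $s\le T$ with $s\to s^*$, let $(\cB)^{c_0}\Subset D_{s^*}$, and let $\gamma_m\leadsto\gamma\ne0$. For $\ell\le L\le m^{2/3}$, put $\Sigma_t=S[\mu_s+(1+t)L\gamma_m]$. Fix $\eps>0$.
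\begin{itemize}
\item[(a)] For large $m$, $\PP[A_s\not\subset\Sigma_\eps]\le m^Ce^{-L}$.
\item[(b)] If $L=\ell$ and $v_\gamma\ge v>0$ at all regular points of $\partial D_{s^*}$, then $\PP[A_s\not\subset\Sigma_\eps]\le m^{1-\pi v^2+o(1)}$.
\end{itemize}
\end{proposition}
\begin{proof}
We describe a procedure for Lemma \ref{least} that is likely to stay in $\Sigma_\eps$. If any step goes wrong, we finish by ordinary IDLA moves. Fix a large $M$, and a small $\eta>0$ to be chosen in Step 4. Tile $\Z^2$ by boxes $Q$ of side $b=\lfloor L^{2/3}\rfloor$. By Lemma \ref{rough}(c), for fixed $t<t'$,
\begin{equation}\label{gap}
d(\Sigma_t,\Sigma_{t'}^c)\ge c(t'-t)L.
\end{equation}

\emph{Step 1: distributing the particles among boxes.} Put $s_0=(s-C_1L/m)_+$, $\beta=\mu_s-\mu_{s_0}+L\gamma_m$, and $S^t=S[\mu_{s_0}+t\beta]$. Thus $S^0=S_{s_0}$ and $S^1=\Sigma_0$. Release the particles of $\mu_s$ in turn. A particle that finds an empty site before leaving $S^0$ settles there. A particle that leaves $S^0$ continues by the rule of Lemma \ref{flash}. Let $\mathcal F$ be the event that $S^0$ is filled. By Proposition \ref{lateprop}(a), $\PP[\mathcal F^c]\le e^{-ML}$ if $C_1$ is large.

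Fix a box $Q$. Let $N_Q$ count the particles that the rule stops in $Q$, let $f$ be as in Lemma \ref{flash}, and put $c_Q=|Q\setminus S^0|$. For $\kappa>0$, optional stopping gives
\[
\EE\Big[(1+\kappa)^{N_Q}\prod_{x\text{ settled}}(1+\kappa f(x))\Big]=\prod_{i\le m^2s}(1+\kappa f(z_i)).
\]
Consequently,
\begin{equation}\label{mgf}
\log\EE\big[(1+\kappa)^{N_Q};\mathcal F\big]\le\kappa\Big(\ip f{\mu_s}-\sum_{S^0\setminus A_0}f\Big)+\frac{\kappa^2}2\sum_{S^0}f^2.
\end{equation}
By Lemma \ref{rough}(c), $\theta_{s_0-C/m}\le\one_{S^0\setminus A_0}$. By Lemma \ref{flash} and Harnack's inequality, the term in parentheses is therefore at most
\[
\ip f{\mu_s-\mu_{s_0-C/m}}\le c_Q-L\ip f{\gamma_m}+C|Q|/L.
\]

On $S^0$, the function $f$ is a positive mixture of functions $G_{S^t}(\cdot,y)$, with $y\in S^t$ adjacent to $(S^t)^c$. Minkowski's inequality thus gives $\sum_{S^0}f^2\le\Theta\ip f{\gamma_m}^2$. Here we may take $\Theta=C\ell$ by Lemma \ref{rough}(b), and in case (b) we may take $\Theta=(1+o(1))\ell/(2\pi v^2)$ by Lemma \ref{sharp}.

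Fix $\lambda>0$, and take $\kappa=\lambda L/(L\ip f{\gamma_m}+\eta|Q|/2)$. Then $\kappa^2|Q|=O(L^{2/3})$, and \eqref{mgf} with Markov's inequality gives
\[
\log\PP[N_Q>c_Q+\eta|Q|;\mathcal F]\le-\lambda L+\lambda^2\Theta/2+o(L).
\]
Choose $\lambda=2$ in case (a) and $\lambda=2\pi v^2$ in case (b). The particles stop in $\Sigma_\eps\setminus S^0$, which has $O(mL)$ sites. So, outside an event of the probability stated in the proposition, $\mathcal F$ occurs and $N_Q\le c_Q+\eta|Q|$ for all $Q$.

\emph{Step 2: parking within a box.} Treat the $N_Q$ particles of $Q$ in turn. Let $E$ be the set of sites of $Q\setminus S^0$ at which no particle has yet parked. If $|E|<\eta|Q|$, the particle \emph{fails}. This happens to at most $2\eta|Q|$ particles. Otherwise it walks until it reaches $E$, where it parks, or until it leaves the disk $B$ of radius $R=L^{5/6}$ about $Q$, in which case it also fails.

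On $Q$ we have $G_B\one_E=\frac{|E|}{2\pi}(\log(R/b)+O_\eta(1))$. By optional stopping, the second kind of failure has conditional probability $o(1)$. The probability of more than $\eta|Q|$ such failures is thus at most $2^{2|Q|}o(1)^{\eta|Q|}\le e^{-|Q|}$. We may therefore assume that each box has at most $3\eta|Q|$ failures. By \eqref{gap}, all moves so far lie in $\Sigma_{\eps/4}$.

\emph{Step 3: diluting the failed particles.} Each failed particle draws $t$ uniformly from $[\eps/2,3\eps/4]$ and walks until it leaves $\Sigma_t$. For a finite set $\Gamma$, let $h(x)$ be the probability that such a particle, started at $x$, ends in $\Gamma$. By Lemma \ref{flash}, $h$ is harmonic on $\Sigma_{\eps/2}$ and $L\ip h{\gamma_m}\le4|\Gamma|/\eps$.

Let $Q$ be a box with $N_Q>0$, and let $5Q$ be the concentric box five times as wide. Since $Q\not\subset A_0$ and $D_0$ is smooth, $|5Q\setminus A_0|\ge|Q|$. Put $\mu^+=\mu_s+(1+\eps/4)L\gamma_m$ and $\mu^-=\mu_{s_0-L/m}$. By Lemma \ref{rough}(c), $\theta[\mu^+]-\theta[\mu^-]=1$ on $5Q\setminus A_0$. By \eqref{gap} and Harnack's inequality, the values of $h$ within distance $2R$ of $Q$ are comparable. So, given Steps 1 and 2, the expected number of particles ending in $\Gamma$ is at most
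\[
C\eta\sum_Q\sum_{5Q\setminus A_0}h\le C\eta\ip h{\theta[\mu^+]-\theta[\mu^-]}=C\eta\ip h{\mu^+-\mu^-}\le C\eta|\Gamma|.
\]
The constants here do not depend on $\eta$. The walks are independent, so at least $|\Gamma|$ of them end in $\Gamma$ with probability at most $(eC\eta)^{|\Gamma|}$.

\emph{Step 4: resolving collisions.} Now let the failed particles perform IDLA among themselves, ignoring all others. Each connected component $\Gamma$ of the resulting set contained exactly $|\Gamma|$ of them after Step 3. At most $Cm^216^j$ connected sets of size $j$ meet $\Sigma_\eps$. Given $c'>0$, we can therefore choose $\eta$ so small that all components have fewer than $c'L$ sites, except with probability $e^{-ML}$. For small $c'$, \eqref{gap} shows that these components lie in $\Sigma_\eps\setminus\Sigma_{\eps/4}$, away from all settled and parked particles. The final configuration then has at most one particle per site, and no particle has left $\Sigma_\eps$.
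\end{proof}

\begin{corollary}\label{sandwich}
For large $m$ and $\ell\le L\le\sqrt m$, with probability at least $1-e^{-L}$,
\[
mD_{s-CL/m}\subset A_s\subset mD_{s+CL/m}\qquad\text{for all }s\le T.
\]
\end{corollary}
\begin{proof}
At each of the $O(m^2)$ particle times, apply Propositions \ref{lateprop}(a) and \ref{earlyprop}(a), with $\gamma_m=m\one_o$ and a large multiple of $L$. Then use \eqref{sweep} and Lemma \ref{compare}.
\end{proof}

\section{Early and late points occur}\label{lower}
Let $\cG$ be the event that $mD_{s-C_2\ell/m}\subset A_s\subset mD_{s+C_2\ell/m}$ for all $s\le T$. By Corollary \ref{sandwich}, we can make $\PP[\cG^c]$ smaller than any given power of $m$ by choosing $C_2$ large.

\subsection{Laplace transforms}
\begin{lemma}\label{laplace}
Let $h_i$ be deterministic functions, with $h_i$ harmonic and $|h_i|\le m^{-c}$ on $\Omega_i=mD_{i/m^2+2C_2\ell/m}$. Suppose that $\sum h_i(z_i)^2\le C_3\ell$, and that $\sum h_i(x_i)^2\le C_3\ell$ for any collection of distinct sites $x_i\in\Omega_i$. Put
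\[
Y=\sum_i\big(h_i(X_i)-h_i(z_i)\big),\qquad W=\sum_i\big(h_i(X_i)^2-h_i(z_i)^2\big).
\]
Then $\EE[e^{Y-W/2};\cG]\le1+o(1)$, with equality if $\PP[\cG^c]\le m^{-C_3-1}$.
\end{lemma}
\begin{proof}
Let $\Pi(h)=\prod_i(1+h_i(X_i))/(1+h_i(z_i))$, where the product is stopped after the first $i$ with $X_i\notin mD_{i/m^2+C_2\ell/m}$. By optional stopping, $\EE\Pi(h)=\EE\Pi(2h)=1$. Expanding the logarithm gives $\Pi(h)=e^{Y-W/2+o(1)}$ on $\cG$, and $\Pi(h)^2\le2m^{C_3}\Pi(2h)$ always. By Cauchy--Schwarz, $\EE[\Pi(h);\cG^c]^2\le2m^{C_3}\PP[\cG^c]$.
\end{proof}

\subsection{The second moment estimate}
\begin{proposition}\label{lowerprop}
Let $s^*\in(0,T]$ be regular, $x^*\in\partial D_{s^*}$, and $a>0$. Let $\mathcal T$ be $\{s^*\}$, with $k=1$, or a deterministic subset of $[s^*-1/\ell,s^*]$ of measure at least $c/\ell$, with $k=2$. Let $\mathcal E^+$ be the event that, for some $s\in\mathcal T$, a site within $Cm/\ell$ of $mx^*$ lies in $A_s\setminus(mD_s)^{a\ell}$. Define $\mathcal E^-$ in the same way with $(mD_s)_{a\ell}\setminus A_s$. Then $\PP[\mathcal E^\pm]\to1$ if $\pi a^2<k$, and $\PP[\mathcal E^\pm]\ge m^{k-\pi a^2-o(1)}$ otherwise.
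\end{proposition}
\begin{proof}
Near $s^*$ the curves $\partial D_s$ are uniformly smooth. By Lemma \ref{speed}(a), they move at speeds bounded above and below. Fix $a<a'<a''$, with $\pi a''^2<k$ if $\pi a^2<k$. Let $N$ be a large integer, and put $\eps=1/N$, $r_j=m^{1-j\eps}$, and $\rho=r_{N-1}=m^\eps$.

\emph{Step 1: the martingales.} Take a maximal $\rho/m$-separated set of times $s\in\mathcal T$. For each, choose a $\rho$-separated set of $\asymp m/(\ell\rho)$ points $\xi\in m\partial D_s$ within $Cm/\ell$ of $mx^*$. The set $\mathcal X$ of all these points has size $(m/\rho)^km^{o(1)}$. A disk of radius $r\ge\rho$ contains at most $C(r/\rho)^k$ of them.

For $\xi\in\mathcal X$, let $s$ be its time, $n$ the outer unit normal at $\xi$, and $\zeta$ a site nearest to $\xi+\rho n$. As in \cite{JLS1,D1}, we use a discrete derivative of the potential kernel:
\[
H_\xi(x)=-2\nabla_ng(x-\zeta)=\frac{n\cdot(\zeta-x)}{\pi|\zeta-x|^2}+O(|\zeta-x|^{-2}).
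\]
It is harmonic except within one step of $\zeta$. Put $s_0=0$, $s_j=s-r_j/m$ for $1\le j\le N-2$, and $s_{N-1}=s$. Define
\[
Y_j(\xi)=\sum_{m^2s_j<i\le m^2s_{j+1}}\big(H_\xi(X_i)-H_\xi(z_i)\big),\qquad\phi_{j,\xi}=H_\xi\one_{mD_{s_{j+1}}\setminus mD_{s_j}}.
\]
For $1\le j\le N-2$, we have $|\phi_{j,\xi}(x)|\le C/(r_{j+1}+|x-\xi|)$, and $\phi_{j,\xi}$ is supported in a band of width $O(r_j)$. Integrating $\cos^2\vartheta/(\pi r)^2$ over a half-annulus gives
\begin{equation}\label{norms}
V_j(\xi):=\|\phi_{j,\xi}\|_2^2=(\eps+o(1))\frac\ell{2\pi},\qquad\sum_{|x-\xi|\ge R}\phi_{j,\xi}(x)^2\le\frac{Cr_j}R\quad(R\ge r_j/2).
\end{equation}

Let $Y$ be a linear combination, with bounded coefficients, of the $Y_j(\xi)$ and $Y_j(\xi')$ with $j\ge1$. Let $\phi$ be the same combination of the $\phi_{j,\xi}$ and $\phi_{j,\xi'}$. We apply Lemma \ref{laplace}. Its constant $C_3$ does not depend on $C_2$, so we may take $C_2$ large enough for equality. The source terms in $W$ total $O(r_1/m)$. On $\cG$, the sum $\sum h_i(X_i)^2$ differs from $\|\phi\|_2^2$ only through boundedly many bands of width $O(\ell)$, each contributing $O(\ell/\rho)$. Therefore, uniformly,
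\begin{equation}\label{gauss}
\EE[e^Y;\cG]=\exp\big(\tfrac12\|\phi\|_2^2+o(1)\big).
\end{equation}

For a fixed $\xi$, the $\phi_{j,\xi}$ are orthogonal. For $\xi\ne\xi'$, split the plane at distance $|\xi-\xi'|/2$ from $\xi$, and use \eqref{norms} and Cauchy--Schwarz. For $j,j'\ge1$ this gives
\begin{equation}\label{cov}
\ip{\phi_{j,\xi}}{\phi_{j',\xi'}}=\begin{cases}O(\sqrt\ell)&\text{if }|\xi-\xi'|\ge r_j,\\ o(1)&\text{if }|\xi-\xi'|\ge r_1\ell^2.\end{cases}
\end{equation}

\emph{Step 2: some martingale is large.} Put $\lambda=2\pi a''$ and
\[
Z=\frac{\one_\cG}{|\mathcal X|}\sum_{\xi\in\mathcal X}\ \prod_{j=1}^{N-2}e^{\lambda Y_j(\xi)-\lambda^2V_j(\xi)/2}\,\one\big\{|Y_j(\xi)-\lambda V_j(\xi)|\le\eps V_j(\xi)\big\}.
\]
Without the indicators in the product, the mean would be $1+o(1)$ by \eqref{gauss}. Using \eqref{gauss} with coefficient $\lambda\pm\eps$ on $Y_j$ shows that the $j$th indicator removes at most $Ce^{-\eps^2V_j/2}$. Thus $\EE Z=1+o(1)$.

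By \eqref{gauss} and \eqref{cov}, pairs with $|\xi-\xi'|\ge r_1\ell^2$ contribute at most $1+o(1)$ to $\EE Z^2$. For any other pair, let $j$ be the number of indices $i\in[1,N-2]$ with $r_i>|\xi-\xi'|$. The pairs with a given $j$ form a fraction at most $m^{-k\eps\max(j,1)+o(1)}$ of all pairs. Because of its indicator, each of the first $j$ factors for $\xi$ is at most $m^{\eps\alpha+o(1)}$, where $\alpha=\pi a''^2+a''\eps$. By \eqref{gauss} and \eqref{cov}, the product of all remaining factors has mean at most $m^{o(1)}$. Hence
\[
\EE Z^2\le1+o(1)+\sum_{j=1}^{N-2}m^{j\eps(\alpha-k)+o(1)}.
\]
So $\PP[Z>0]\to1$ if $\alpha<k$, and $\PP[Z>0]\ge m^{k-\alpha-o(1)}$ otherwise.

The particles counted in $Y_0(\xi)$ satisfy $\sum H_\xi(X_i)^2\le C\eps\ell$ on $\cG$. The upper bound in Lemma \ref{laplace}, with coefficients $\pm\eps^{-1/2}$, gives $\PP[\max_\xi|Y_0(\xi)|>\eps^{1/4}\ell;\cG]\le m^{C-\eps^{-1/4}}$. For small $\eps$ this is negligible compared with $\PP[Z>0]$. Thus, with probability at least $(1-o(1))\PP[Z>0]$, the event $\cG$ occurs and some $\xi$ satisfies
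\begin{equation}\label{large}
\ip{H_\xi}{\Xi_s}=\sum_{j=0}^{N-2}Y_j(\xi)\ge a'\ell,\qquad\text{where }\Xi_s=\one_{A_s\setminus A_0}-\theta_s.
\end{equation}
The equality holds because $H_\xi$ is harmonic on $S_s$.

\emph{Step 3: a large martingale forces an early point.} Let $\sd$ be the signed distance to $m\partial D_s$, positive outside. We have $|\Xi_s|\le1$, and on $\cG$ the function $\Xi_s$ is supported in the band $|\sd|\le C\ell$. If $x$ is in this band and $x'$ is its projection to $m\partial D_s$, then
\[
H_\xi(x)=\frac{\rho}{\pi|\zeta-x|^2}+\frac{n\cdot(\xi-x')}{\pi|\zeta-x|^2}+O\Big(\frac\ell{|\zeta-x|^2}\Big).
\]
The last term sums to $O(\ell^2/\rho)$ over the band.

The middle term is $O(1/m)$, because the curvature is bounded. Let $n^*$ be the outer unit normal at $x^*$. The function $n^*\cdot(x^*-y)/(\pi|x^*-y|^2)$ on $\partial D_{s^*}$ has a bounded continuous extension $\omega$ to the plane. When $x/m$ stays away from $x^*$, the middle term equals $(\omega(x/m)+o(1))/m$.

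Given $\eps'>0$, solve the discrete Dirichlet problem on $m(D_{s^*})^\eta$ with boundary data $\omega(\cdot/m)$. For a small fixed $\eta$, the solution $h$ is within $\eps'$ of $\omega(\cdot/m)$ on all our bands. On $\cG$, the process $\ip h{\Xi_s}$, $s\le s^*$, agrees with a martingale having $O(m^2)$ bounded increments. By Azuma's inequality, its absolute value stays below $m\ell^{3/4}$ except with probability $e^{-c\ell^{3/2}}$. Outside that event, the middle term contributes at most $(C\eps'+o(1))\ell$ to \eqref{large}.

The first term is positive, and sites farther than $\rho\ell$ from $\xi$ contribute $O(1)$ through it. If $\mathcal E^+$ fails, Lemma \ref{compare} gives $\Xi_s\le\one\{-C\sqrt\ell\le\sd\le a\ell\}$ at the remaining sites. The Poisson kernel has integral one, so the first term then contributes at most $(a+o(1))\ell$. For small $\eps'$ this contradicts \eqref{large}.

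Hence $\PP[\mathcal E^+]\ge(1-o(1))\PP[Z>0]$. Taking $a''$ close to $a$ and $\eps$ small proves the claim for $\mathcal E^+$. For $\mathcal E^-$, replace $H_\xi$ by $-H_\xi$, and note that $-\Xi_s\le\one\{-a\ell\le\sd\le C\sqrt\ell\}$ near $\xi$ if $\mathcal E^-$ fails.
\end{proof}

\section{Proofs of the main results}\label{proofs}
\begin{proof}[Proof of Theorem \ref{main1}]
The lower bounds are Proposition \ref{lowerprop} with $s^*=\max J$.

\emph{Inner error.} For each site $\zeta\notin A_0$, let $s$ be the first time in $J$ with $d(\zeta,mD_s^c)\ge a\ell$, if there is one. It suffices to sum $\PP[\zeta\notin A_s]$ over $\zeta$. Put $\sigma=\tau(\zeta/m)$. By Corollary \ref{sandwich}, sites with $s-\sigma>C\ell/m$ contribute negligibly when $C$ is large. There are at most $m^{k+o(1)}$ other sites. Given any sequence of them, pass to a subsequence along which $s\to s^*\in J$, $\zeta/m\to x^*$, and $\frac m\ell(\nu_s-\nu_\sigma)\to\gamma$. Since $\zeta/m\in\partial D_\sigma$, Lemma \ref{speed}(a) gives $v_\gamma(x^*)\ge a$. By continuity of $v_\gamma$ and Proposition \ref{lateprop}(b), $\PP[\zeta\notin A_s]\le m^{-\pi a^2+o(1)}$.

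\emph{Outer error.} The front has bounded speed on $J$, so it suffices to consider $O(m^{k-1})$ times spaced $1/m$ apart. We must then show that $\PP[\Out_m(s)>a\ell/m]\le m^{1-\pi a^2+o(1)}$ whenever $s\to s^*\in J$.

Fix $v<v'<a$. There is a measure $\gamma$ compactly supported in $D_{s^*}$ with $v\le v_\gamma\le v'$ on all of $\partial D_{s^*}$. Indeed, let $d=d(\cdot,D_{s^*}^c)$. Arclength on the curve $\{d=\eta\}$ differs from $-\Delta(d\wedge\eta)$ by a bounded function supported in $\{d<\eta\}$. So its speed tends to $1$ uniformly as $\eta\to0$, and a multiple of it will do.

Apply Proposition \ref{earlyprop}(b) with $\gamma_m=[\gamma]/m$, enlarging $K'$ and $\cB$ to contain the support of $\gamma$. Outside an event of probability $m^{1-\pi v^2+o(1)}$, we get $A_s\subset S[\mu_s+[t\gamma]]$, where $t=(1+\eps)\ell/m$.

It remains to locate this deterministic set. Let $\Omega=D_{s+2\delta}$, so that $m\Omega$ contains $A_0$ and the support of $\theta_s$. Let $W$ be the sandpile odometer with initial set $m\overline\Omega$ and source $[t\gamma]$. By minimality, $U[\mu_s+[t\gamma]]\le U_s+W$. Now apply Lemma \ref{compare} with initial domain $\Omega$, and then Lemma \ref{speed}(a). The set lies within distance $((1+\eps)v'+o(1))\ell$ of $mD_s$, which is less than $a\ell$ for small $\eps$. Finally, let $v\uparrow a$.
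\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Lemma \ref{compare} gives $\Lambda<\infty$, and $\Lambda>0$ because $\tau$ is not constant. The last statement of the theorem follows from Corollary \ref{sandwich}.

\emph{Upper bounds.} If $\tau_m-\tau>a\Lambda\ell/m$ at $\zeta/m$, then $\zeta\notin A_s$ for $s=\tau(\zeta/m)+a\Lambda\ell/m<T$. By Lemma \ref{speed}(b), Proposition \ref{lateprop}(b) applies along subsequences with $v=a$. Sum over the $O(m^2)$ possible sites.

For early sites, fix $v<v'<a$, and put $t=v\Lambda\ell/m$. For $s\le T-t$, take $\gamma_m=(\mu_{s+t}-\mu_s)/\ell$. By Lemma \ref{speed}(b), every subsequential limit has speed at least $v$ at all regular points. Use Proposition \ref{earlyprop}(b) with a small $\eps$, then \eqref{sweep} and Lemma \ref{compare}. Outside an event of probability $m^{1-\pi v^2+o(1)}$,
\[
A_s\subset S[\mu_{s+t}+\eps\ell\gamma_m]\subset S_{s+t+C\eps t}\subset mD_{s+v'\Lambda\ell/m}.
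\]
Sum over $s\in\frac1m\Z$, and let $v\uparrow a$.

\emph{Lower bounds.} Fix $\eps>0$. Almost every time is regular, so by the coarea formula $\nabla\tau=0$ at almost every point whose arrival time is not a regular time in $(0,T)$. We can therefore choose a point $x^*$ of differentiability with $|\nabla\tau(x^*)|>\Lambda/(1+\eps)$ such that $s^*=\tau(x^*)\in(0,T)$ is regular.

Let $\Psi(s)=v_{\nu_s}(x^*)$, computed in $D_{s^*}$. This function is increasing and Lipschitz. By Lemma \ref{speed}(a), for $s<s'$ tending to $s^*$, the fronts at these two times are a distance $\Psi(s')-\Psi(s)+o(s'-s)$ apart at points tending to $x^*$. Taking $s'=s^*$ shows that $\Psi$ has left derivative $1/|\nabla\tau(x^*)|$ at $s^*$.

Put $t=a\Lambda\ell/m$. The mean of $|\Psi(s\pm t)-\Psi(s)|$ over $s\in[s^*-1/\ell,s^*]$ is then at most $(1+\eps+o(1))a\ell/m$. So this quantity is at most $(1+2\eps)a\ell/m$ on a set $\mathcal T^\pm$ of measure at least $c/\ell$. Apply Proposition \ref{lowerprop} to $\mathcal T^\pm$, with $(1+3\eps)a$ in place of $a$. The event $\mathcal E^+$ provides a site of $A_s\setminus mD_{s+t}$, and $\mathcal E^-$ provides a site of $mD_{s-t}\setminus A_s$. These sites have $\tau-\tau_m\ge t$ and $\tau_m-\tau\ge t$, respectively. Since $a$ and $\eps$ are arbitrary, \eqref{law} follows.
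\end{proof}

\begin{proof}[Proof of Proposition \ref{hole}]
Let $D_0=\{1<|x|<2\}$, and let the sources be growing annuli around the circle $|x|=3/2$. Since $u_s\ge cs\,d(\cdot,D_0^c)$ and $\Delta u_s\le1$, the origin is covered once $s$ is large. With enough annuli, the hole therefore closes at a time $s^*<T$. Until then $D_s=\{r(s)<|x|<R(s)\}$, and
\[
u_s(x)=\frac{|x|^2-r(s)^2}4-\frac{r(s)^2}2\log\frac{|x|}{r(s)}\qquad\text{for }r(s)\le|x|\le1.
\]
Evaluating \eqref{incr} at $|x|=1/2$ gives $r(s)^2\log(1/r(s))\asymp s^*-s$. Take $s=s^*-3C_2\ell/m$, so that $mr(s)\asymp\sqrt m$.

Let $H=g-c_g-\frac1{2\pi}\log(mR(s^*))$, which approximates $h(\cdot/m)$ for $h(y)=\frac1{2\pi}\log(|y|/R(s^*))$. For fixed $\lambda\in\R$, apply Lemma \ref{laplace} with $h_i=\lambda H/m$ for $i\le m^2s$. We may take $C_3=1$. On $\cG$ we have $W\to\lambda^2V$, where
\[
V=\int h^2\,\Delta u_{s^*}=2\int u_{s^*}|\nabla h|^2>0.
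\]
So $m^{-1}\sum_{i\le m^2s}(H(X_i)-H(z_i))$ converges in law to a nondegenerate Gaussian. The quantity $\Upsilon=\sum_{A_s}H-\sum_{mD_s}H$ differs from $\sum_{i\le m^2s}(H(X_i)-H(z_i))$ by a deterministic number. Hence $|\Upsilon|>m/\sqrt\ell$ with probability tending to $1$.

On $\cG$, sites near the outer circle contribute $O(\ell^2)$ to $\Upsilon$. If both errors at time $s$ were below $m^{-1/2}\ell^{-2}$, only $O(m/\ell^2)$ sites near the hole would contribute, each by $O(\ell)$. This would give $|\Upsilon|=O(m/\ell)$, a contradiction.
\end{proof}

\section{Concluding remarks}
Our results determine the leading term of the error and nothing finer. By analogy with log-correlated Gaussian fields, one expects a correction of order $m^{-1}\log\log m$. Our argument cannot detect it, since Lemma \ref{compare} loses $m^{-1}\sqrt{\log m}$ and Lemma \ref{sharp} is proved by compactness.

We have removed the smoothness of the flow, but we have kept the other hypotheses of \cite{D1}. The separation of the sources from $\partial D_0$ enters through Harnack's inequality. The connectedness of $D_0$ also prevents two fronts from meeting along an entire closed curve, which would make the Green's function jump in time. It would be interesting to find the exact rate when either assumption fails, for example for the smash sum of two overlapping squares.

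\end{document}
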